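\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\nc}{\newcommand}
\nc{\G}{\mathsf{G}} \nc{\K}{\mathsf{K}} \nc{\Ll}{\mathsf{L}} \nc{\N}{\mathsf{N}}
\nc{\Q}{\mathsf{Q}} \nc{\B}{\mathsf{B}} \nc{\T}{\mathsf{T}} \nc{\Zz}{\mathsf{Z}}
\nc{\ggo}{\mathfrak{g}} \nc{\ngo}{\mathfrak{n}} \nc{\kg}{\mathfrak{k}} \nc{\pg}{\mathfrak{p}}
\nc{\lgo}{\mathfrak{l}} \nc{\ag}{\mathfrak{a}} \nc{\bg}{\mathfrak{b}} \nc{\tg}{\mathfrak{t}}
\nc{\ug}{\mathfrak{u}} \nc{\rg}{\mathfrak{r}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\ZZ}{\mathbb{Z}} \nc{\HH}{\mathbb{H}}
\nc{\ve}{\mathcal{V}} \nc{\ho}{\mathcal{H}} \nc{\sca}{\mathcal{S}} \nc{\dca}{\mathcal{D}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\eps}{\varepsilon} \nc{\unm}{\tfrac12}
\nc{\mcv}{\mathrm{H}} \nc{\Id}{\mathrm{Id}} \nc{\I}{\int_{\G\backslash M}}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\Ad}{Ad}
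\DeclareMathOperator{\Aut}{Aut} \DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ric}{Ric} \DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal} \DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\pr}{pr} \DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\newtheorem{corintro}[teointro]{Corollary}
\renewcommand{\theteointro}{\Alph{teointro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Negative Einstein manifolds with recurrent orbit space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
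We prove that if a unimodular, possibly disconnected, Lie group acts properly and isometrically on a complete negative Einstein manifold with recurrent orbit space, then the orbits of its identity component are symmetric spaces and split off isometrically. In particular, a locally irreducible negative Einstein manifold of finite volume with a local Killing field is locally symmetric. For arbitrary groups with orbit space of finite volume we determine exactly when the orbits split off. They always do if the group is connected, and here finite volume cannot be weakened to recurrence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a connected, complete Einstein manifold with $\ric_g=-g$, and let $\G$ be a closed subgroup of $\Isom(M,g)$, that is, a Lie group acting properly, effectively and isometrically. We assume neither that $\G$ equals its identity component $\G_0$, nor that $\G\backslash M$ is compact. We call $\G\backslash M$ \emph{recurrent} if every positive, $\G$-invariant, superharmonic function on $M$ is constant. Our first result is the following.

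\begin{teointro}\label{thm_unimod}
If $\G$ is unimodular and $\G\backslash M$ is recurrent, then $\G_0$ is semisimple and $M$ is a Riemannian product $\G_0/\K\times Y$. Here $\G_0/\K$ is a symmetric space of non-compact type (a point if $\G_0$ is trivial), and $\G_0$ acts trivially on $Y$.
\end{teointro}

Unimodularity means that $|\det\Ad f|=1$ for all $f\in\G$. For connected $\G$ and compact $\G\backslash M$, Theorem \ref{thm_unimod} is the main theorem of B\"ohm and Lafuente \cite{BL25}. Recurrence is much weaker than compactness: for trivial $\G$ it is parabolicity of $M$, which holds whenever the volume growth is at most quadratic \cite{CY75,Gri99}. No bound on the sectional curvature is required. Since disconnected groups are allowed, the theorem applies to universal covers.

\begin{corintro}\label{cor_cover}
If $M$ has finite volume, or more generally is parabolic, then its universal cover is the Riemannian product of a symmetric space of non-compact type and a manifold with discrete isometry group, either of which may be a point. If the volume is finite, a finite cover of $M$ splits accordingly. In particular, if $M$ is parabolic, locally irreducible, and some open subset carries a non-zero Killing field, then $M$ is locally symmetric.
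\end{corintro}

For compact complex manifolds with ample canonical bundle, the corresponding statement about the biholomorphisms of the universal cover is the theorem of Nadel and Frankel \cite{Nad90,Fra95}; see \cite{FW08} for closed aspherical manifolds. The compact, locally homogeneous case of Corollary \ref{cor_cover} is \cite[Cor.~D]{BL23}.

We turn to arbitrary groups. It was conjectured in \cite{BL25}, and recently proved by Martinez Wagner \cite{MW26}, that the orbits of any \emph{connected} group acting \emph{cocompactly} split off isometrically. We say that $\G\backslash M$ has \emph{finite volume} if Brownian motion on it has a stationary probability measure. Compactness implies finite volume, which implies recurrence, and for unimodular $\G$ this is the usual notion of finite covolume (\S\ref{sec_analysis}).

\begin{teointro}\label{thm_finvol}
If $\G\backslash M$ has finite volume, then the following are equivalent:
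\begin{enumerate}[(a)]
\item $M$ is a Riemannian product $S\times Y$ whose slices $S\times\{y\}$ are the $\G_0$-orbits;
\item $\Ad(\G)\subset\Ad(\G_0)\,C$ for some compact subset $C\subset\Aut(\ggo)$.
\end{enumerate}
In this case $S$ is a simply connected Einstein solvmanifold. In particular, if $\G$ is connected, then $M$ is the product of such a solvmanifold and a complete Einstein manifold of finite volume.
\end{teointro}

This contains the theorem of \cite{MW26}, and hence the Alekseevskii conjecture \cite{BL23}; neither is used in the proof. One might hope for a common generalisation of Theorems \ref{thm_unimod} and \ref{thm_finvol}, namely a splitting for all groups with recurrent orbit space. This is false. In \S\ref{sec_example} we exhibit an irreducible, inhomogeneous example in dimension six which admits both a connected group with recurrent orbit space and a disconnected cocompact group with non-trivial identity component. What does hold in full generality is a normal form.

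\begin{teointro}\label{thm_normal}
Let $\G$ be non-unimodular with $\G\backslash M$ recurrent. Then the nilradical $\N$ of $\G_0$ is non-trivial and simply connected, and the universal cover of $M$ is isometric to $\N\times\RR\times Y$ with the metric
\[
h_y\big(e^{tD/\sqrt{c}}\,\cdot\,,e^{tD/\sqrt{c}}\,\cdot\,\big)+dt^2+g_Y,\qquad c=\tr D .
\]
Here $D$ is a derivation of $\ngo$ with positive eigenvalues, the $h_y$ are left-invariant metrics on $\N$ with $\Ric(h_y)=D-\Id$, the map $y\mapsto h_y$ into the symmetric space $(\sca,g_\sca)$ of inner products on $\ngo$ is harmonic, and $\ric_Y=-g_Y+h^*g_\sca\le 0$.
\end{teointro}

These are the harmonic-Einstein equations of Lott \cite{Lot07}. Lafuente and Thompson \cite{LT25} constructed many Einstein metrics from their solutions, and our example is of this kind. For connected groups with compact, smooth orbit space, the equations were derived in \cite{BL23}; see \cite[\S2]{BL25}.

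Finally, semisimplicity holds up to a sharp spectral threshold. For unimodular $\G$, let $\lambda_0(\G\backslash M)$ be the bottom of the spectrum of $-\Delta$ on $L^2(\G\backslash M)$.

\begin{teointro}\label{thm_gap}
If $\G$ is unimodular and $\lambda_0(\G\backslash M)<\tfrac14$, then $\G_0$ is semisimple.
\end{teointro}

The horocyclic action of $\RR$ on $\HH^2$ has $\lambda_0=\tfrac14$, so the constant is optimal. We do not know whether $\lambda_0(\G\backslash M)=0$ suffices for the splitting in Theorem \ref{thm_unimod}.

Let us describe the proofs. As in \cite{BL23,BL25}, a weighted volume density of the orbits of the nilradical satisfies a differential inequality. Without compactness there is no maximum at which to use it. Instead we integrate it against the product of two resolvents of the Laplacian, one invariant and one transforming by the modular character, and let the spectral parameter tend to zero. Recurrence makes the error terms vanish, and we obtain a function $w$ whose Hessian is known exactly (Proposition \ref{prop_key}). The computation takes place on $M$, so singular orbits cause no difficulty. The test function is modelled on the one in \cite{BL23}, with a harmonic measure in the sense of Garnett \cite{Gar83} in place of the modified Helmholtz decomposition. The idea of a second estimate involving the scalar curvature of the orbits is also from \cite{BL23}.

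We then apply this to the normaliser of a Borel subalgebra. In the unimodular case, averages of the convex function $w$ show that a maximal compact subgroup has a fixed point on each orbit. For Theorem \ref{thm_finvol} we use that $\N\backslash M$ has non-positive Ricci curvature. This inequality, and its use in controlling the remaining Killing fields, were found in the cocompact setting in \cite{MW26}.

The paper is organised as follows. Sections \ref{sec_einstein} and \ref{sec_analysis} contain the geometric and analytic preliminaries, and \S\ref{sec_key} the main estimate. Theorem \ref{thm_normal} is proved in \S\ref{sec_nil}, Theorem \ref{thm_unimod} and Corollary \ref{cor_cover} in \S\ref{sec_unimod}, Theorem \ref{thm_finvol} in \S\ref{sec_split}, and Theorem \ref{thm_gap} in \S\ref{sec_gap}. The example is in \S\ref{sec_example}, and Appendix \ref{app_lie} collects two facts from Lie theory. Our notation mostly follows \cite{BL25}. In particular, $U^*$ is the Killing field of $U\in\ggo$, and $\mathfrak s\cdot p=\{U^*_p:U\in\mathfrak s\}$.

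\section{The Einstein equation with symmetries}\label{sec_einstein}

In this section $\N$ is a closed, connected, nilpotent group of isometries, and we work on an invariant open set where it acts freely, with quotient $P$. We write $\ve,\ho$ for the vertical and horizontal distributions, $A$ for O'Neill's tensor, $L_XU=\ve\nabla_UX$ for the shape operators, $\mcv$ for the mean curvature vector, so that $\tr L_X=-\la\mcv,X\ra$, and $\Ric^\N$ for the Ricci endomorphism of the orbits. By \cite[Thm.~2.2]{BL23}, the Einstein equation gives
\begin{align}
\textstyle\sum_i(\nabla_{X_i}L)_{X_i}-L_\mcv&=\Id+\Ric^\N+A^*A\qquad\text{on }\ve,\label{eq_EV}\\
\ric^P(X,X)&=-|X|^2+2|A_X|^2+|L_X|^2-\la\nabla_X\mcv,X\ra.\label{eq_EH}
\end{align}
Here $\{X_i\}$ is a horizontal orthonormal frame, and $A^*A\ge0$ vanishes only where $A$ does. Endomorphisms of $\ve$ are extended by zero on $\ho$.

Let $\sca$ be the space of inner products on $\ngo$. We identify $T_h\sca$ with the $h$-symmetric endomorphisms in such a way that the geodesics are $h_t=h(e^{tL}\cdot,e^{tL}\cdot)$, and set $g_\sca(L,L)=\tr L^2$. This metric has non-positive curvature. Define $h:M\to\sca$ by $h_p(U,V)=\la U^*,V^*\ra_p$, and identify $(\ngo,h_p)$ with $\ve_p$. If an isometry $f$ normalises $\N$, then
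\begin{equation}\label{eq_equiv}
h_{fp}(\Ad_fU,\Ad_fV)=h_p(U,V).
\end{equation}

\begin{lemma}\label{lem_chain}
Let $F\in C^\infty(\sca)$ be such that $u=F\circ h$ is $\N$-invariant, and set $E=(\nabla F)\circ h$. Then $\la\nabla u,\nabla\psi\ra=\la E,\Hess\psi\ra$ for every smooth $\N$-invariant $\psi$, and
\[
\Delta u=\textstyle\sum_i\Hess F(L_{X_i},L_{X_i})+\la E,\Id+\Ric^\N+A^*A\ra .
\]
\end{lemma}

\begin{proof}
Along a horizontal geodesic with velocity $X$ we have $\ve\nabla_XU^*=L_XU^*$. Hence $dh(X)=L_X$, parallel transport in $\ve$ induces parallel transport in $\sca$, and the acceleration of $h$ is the vertical part of $(\nabla_XL)_X$. The first claim follows since $\Hess\psi|_\ve=L_{\nabla\psi}$. The second follows from $\Delta u=\sum_i\Hess u(X_i,X_i)-du(\mcv)$ and \eqref{eq_EV}.
\end{proof}

We use the following convex functions on $\sca$. For a finite family $\omega=(\omega_\alpha)$ of non-zero vectors in $\Lambda^k\ngo_\CC$, let
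\[
F_\omega(h)=\unm\log\textstyle\sum_\alpha|\omega_\alpha|_h^2 .
\]
Decomposing into eigenvectors of $L$ shows that $e^{2F_\omega(h_t)}$ is a positive combination of exponentials in $t$. Thus $F_\omega$ is convex with bounded gradient, and $\Hess F_\omega(L,L)=0$ if and only if all $\omega_\alpha$ lie in one eigenspace of $L$. When $\omega$ is a generator of the top exterior power of a subspace $V$ of $\ngo$ or $\ngo_\CC$, we write $F_V$. Then $dF_V(L)=\tr(\pr_VL)$, where $\pr_V$ is the $h$-orthogonal projection, and $\Hess F_V(L,L)=0$ if and only if $LV\subset V$.

Next, let $\mu_{ijk}$ be the structure constants of $\ngo$ in an $h$-orthonormal eigenbasis of $L$, with eigenvalues $l_i$. The standard formulae for nilpotent groups read
\[
\scal(h_t)=-\tfrac14\textstyle\sum\mu_{ijk}^2e^{2t(l_k-l_i-l_j)},\qquad
\tr(\Ric_hL)=\tfrac14\sum\mu_{ijk}^2(l_k-l_i-l_j).
\]
So $-\unm\scal$ is convex with gradient $\Ric_h$, and its Hessian vanishes on $L$ only if $L$ is a derivation.

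Our only input from the theory of homogeneous Einstein spaces is the following consequence of real geometric invariant theory; see \cite{Lau10}, \cite{BL18}, \cite[\S\S4--5, App.~D]{BL23} and \cite[\S\S3--4]{BL25}.

\begin{proposition}\label{prop_git}
Let $\ngo\neq0$ be nilpotent. There are $\Aut(\ngo)$-invariant subspaces $\ngo=\ngo_1\supset\dots\supset\ngo_l$ and numbers $m_j>0$ such that, for all $h\in\sca$ and $\varphi\in\Aut(\ngo)$, the endomorphism $\beta^+=\sum_jm_j\pr_{\ngo_j}$ satisfies
\[
|\beta^+|^2=\tr\beta^+=:c,\qquad \la\Ric_h,\beta^+\ra\ge0,\qquad\text{and}\qquad \textstyle\prod_j\big|\det\varphi|_{\ngo_j}\big|^{m_j}=|\det\varphi| .
\]
\end{proposition}

In the notation of \cite{BL25}, $\ngo_j$ is the sum of the eigenspaces of $\beta^+$ from the $j$-th smallest eigenvalue on, and $\sum m_jF_{\ngo_j}=\log v_{\beta^+}$. For abelian $\ngo$ one takes $\beta^+=\Id$. Since $\beta^+>0$ and $|\beta^+|^2=\tr\beta^+$, some eigenvalue is at least $1$, so $c\ge1$.

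\section{Analysis on the orbit space}\label{sec_analysis}

\subsection{Densities}\label{sec_dens}
Set $\chi(f)=|\det\Ad f|$ for $f\in\G$. A \emph{density} is a function $\rho$ on $M$ with $\rho\circ f=\chi(f)\rho$ for all $f\in\G$. Fix a left Haar measure $df$. By properness there is a smooth \emph{cut-off} $\theta\ge0$ with $\int_\G\theta(f^{-1}x)\,df=1$ for all $x$, whose support is compact over compact subsets of $\G\backslash M$ \cite[Ch.~VII, \S2.4]{Bou04}. The \emph{mass} of a density is
\[
\I\rho:=\int_M\theta\rho .
\]
For a function $F$ on $M$, non-negative or compactly supported, $F^\natural(x)=\int_\G F(f^{-1}x)\chi(f)\,df$ is a density. We have $(\theta\rho)^\natural=\rho$. Since $\chi(f)\,df$ is the image of $df$ under inversion, Fubini's theorem gives $\I F^\natural=\int_MF$. In particular, the mass does not depend on $\theta$. This remark applies to any proper, measure-preserving action.

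If $Z$ is an invariant, locally Lipschitz vector field with cocompact support (that is, compact modulo $\G$) and $\rho$ is smooth, then $\divg(\rho Z)=(\divg(\theta\rho Z))^\natural$ has mass zero. So we may integrate by parts. The heat semigroup $P_t$ of $M$ is symmetric and commutes with $\natural$, and $P_t1=1$ because the Ricci curvature is bounded below \cite{Gri99}. Hence, for invariant $\psi\ge0$ and densities $\rho\ge0$,
\begin{equation}\label{eq_dual}
\I\psi\,P_t\rho=\I\rho\,P_t\psi .
\end{equation}

\subsection{Resolvents}
Fix an invariant function $\nu_0$ and a density $\nu_1$, both smooth, non-negative, non-zero and with cocompact support. For $0<\eps\le1$ put
\[
\xi_i=\int_0^\infty e^{-\eps t}P_t\nu_i\,dt,\qquad i=0,1 .
\]
Then $\xi_0$ is bounded and invariant, $\xi_1$ is a density, and \eqref{eq_dual} gives
\begin{equation}\label{eq_mass}
\eps\I\xi_1=\I\nu_1,\qquad \I\nu_0\xi_1=\I\nu_1\xi_0 .
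\end{equation}
Both are therefore locally integrable, hence smooth, positive solutions of $(\eps-\Delta)\xi_i=\nu_i$. We call a smooth function $F$ \emph{tame} if $dF$ is invariant and $|\nabla F|$ and $\Delta F$ are bounded.

\begin{lemma}\label{lem_res}
The functions $\log\xi_i$ are tame, and $\xi_0\to0$ at infinity in $\G\backslash M$.
\end{lemma}

\begin{proof}
The invariant function $|\nabla\log\xi_i|$ is bounded on the $1$-neighbourhood of $\supp\nu_i$ by cocompactness, and elsewhere by the Cheng--Yau gradient estimate \cite{CY75}. The equation then bounds $\Delta\log\xi_i$. Suppose that $B_R(x)$ misses $\supp\nu_0$. By Laplacian comparison, $v=\cosh(\frac\eps n d(x,\cdot))$ satisfies $\Delta v\le\eps v$ in the barrier sense. The maximum principle gives $\xi_0(x)\le\sup\xi_0/\cosh(\eps R/n)$.
\end{proof}

Taking $\eps=1$ and $r=-\log(\xi_0/\sup\xi_0)\ge0$, we obtain a tame invariant function which is proper on $\G\backslash M$. Let $\psi_k=\eta(r-k)$, where $\eta$ is smooth and non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The $\psi_k$ have cocompact support and increase to $1$, while $|\nabla\psi_k|$ and $\Delta\psi_k$ are uniformly bounded and vanish on $\{r<k\}$.

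\begin{lemma}\label{lem_cut}
Let $\rho>0$ be a smooth density of finite mass with $|\nabla\log\rho|$ bounded, and let $\Vert\cdot\Vert$ be the norm of $L^2(\rho)$.
\begin{enumerate}[(i)]
\item If $F$ is tame, then $\Vert\Hess F\Vert<\infty$. Moreover, $\Vert\Hess\psi_k\Vert\to0$.
\item Let $Z$ be an invariant, locally Lipschitz vector field with $|Z|\in L^1(\rho)$. If $\divg(\rho Z)$ is integrable or non-negative, then its mass is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply Bochner's formula
\begin{equation}\label{eq_bochner}
\unm\Delta|\nabla F|^2=|\Hess F|^2+\la\nabla F,\nabla\Delta F\ra-|\nabla F|^2
\end{equation}
by $\psi^2\rho$, where $\psi=\psi_j$, and integrate by parts:
\[
\Vert\psi\Hess F\Vert^2=\Vert\psi\Delta F\Vert^2+\Vert\psi\nabla F\Vert^2+\I\big\la\Delta F\,\nabla F-\Hess F(\nabla F),\nabla(\psi^2\rho)\big\ra .
\]
As $|\nabla(\psi^2\rho)|\le C\psi\rho$, absorbing and letting $j\to\infty$ gives $\Vert\Hess F\Vert\le C'(\Vert\Delta F\Vert+\Vert\nabla F\Vert)$ with $C'$ independent of $F$. This proves (i). For (ii), let $k\to\infty$ in $\I\psi_k\divg(\rho Z)=-\I\rho\la Z,\nabla\psi_k\ra$.
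\end{proof}

\subsection{Recurrence and finite volume}
Explicitly, $\G\backslash M$ has finite volume if it carries a probability measure $\mu$ with $\int P_tF\,d\mu=\int F\,d\mu$ for all bounded, continuous, invariant $F$. Such a measure has full support, since the heat kernel is positive. It exists if $\G\backslash M$ is compact, by the Krylov--Bogolyubov theorem.

\begin{lemma}\label{lem_rec}
If $\G\backslash M$ has finite volume, then it is recurrent. If $\G\backslash M$ is recurrent and $\Q\le\G$ is closed and cocompact, then $\Q\backslash M$ is recurrent.
\end{lemma}

\begin{proof}
Let $s>0$ be invariant and superharmonic, and $s_m=\min(s,m)$. Then $P_ts_m\le s_m$, and both sides have the same $\mu$-integral. So $s_m$ is harmonic for every $m>0$, which forces $s$ to be constant. If $s$ is only $\Q$-invariant, then $\min_{f\in\Q\backslash\G}s(fx)$ is positive, $\G$-invariant and superharmonic, hence constant. Thus $s$ attains its infimum, and is constant.
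\end{proof}

\begin{lemma}\label{lem_limit}
Let $\G\backslash M$ be recurrent, fix $p_0\in M$, and set $\phi_i=\xi_i/\xi_i(p_0)$. Along a sequence $\eps\to0$ we have, in $C^\infty_{\rm loc}$,
\[
\nu_i/\xi_i\to0,\qquad\phi_0\to1,\qquad\phi_1\to e^{-w},
\]
where $e^{-w}$ is a harmonic density. If $\G$ is cocompact in a closed group $\G'$ of isometries and $\G'\backslash M$ has finite volume, then we can arrange that $e^{-w}$ has finite mass.
\end{lemma}

\begin{proof}
The $\xi_i$ increase as $\eps\downarrow0$, and on each compact set Harnack's inequality gives $\sup\xi_i\le C(\inf\xi_i+1)$ uniformly in $\eps$. So $\xi_i$ either stays locally bounded or tends to $\infty$ locally uniformly. A finite limit of $\xi_0$ would be a non-constant, positive, invariant, superharmonic function. Hence $\xi_0\to\infty$, and then $\xi_1\to\infty$ by \eqref{eq_mass}. By Schauder estimates the $\phi_i$ subconverge to positive harmonic functions, and the limit of $\phi_0$ is $1$ by recurrence.

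For the last claim choose $\nu_0$ to be $\G'$-invariant. Stationarity gives $\eps\int\xi_0\,d\mu=\int\nu_0\,d\mu>0$, so $\eps\sup\xi_0$ is bounded away from zero. By Lemma \ref{lem_res} and the maximum principle, the supremum is attained on $\supp\nu_0$, where $\phi_0\to1$ uniformly. So $\eps\,\xi_0(p_0)$ is bounded away from zero. By the second identity in \eqref{eq_mass}, so is $\eps\,\xi_1(p_0)$. The first identity now bounds the mass of $\phi_1$, and Fatou's lemma applies.
\end{proof}

\begin{remark}\label{rem_unimod}
If $\G$ is unimodular, densities are invariant functions, so $w$ is constant. By Lemma \ref{lem_limit} and \eqref{eq_dual}, $\G\backslash M$ then has finite volume if and only if $\I1<\infty$.
\end{remark}

\section{The main estimate}\label{sec_key}

Call a smooth function $F$ \emph{equivariant} if either $F$ is invariant or $e^{-F}$ is a density.

\begin{definition}
A pair $(u,E)$, consisting of an equivariant function and a continuous, invariant field of symmetric endomorphisms of $TM$, is \emph{admissible} if
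\[
\Delta u\ge|E|^2\qquad\text{and}\qquad\la\nabla u,\nabla F\ra=\la E,\Hess F\ra\quad\text{for all equivariant }F .
\]
\end{definition}

Let $\N$ be the nilradical of $\G_0$. It is closed, and $\chi=1$ on $\N$, so equivariant functions are $\N$-invariant. Its maximal compact subgroup $\T$ is a central torus, and both groups are normal in $\G$. If $\T$ is trivial, then $\N$ is simply connected and acts freely.

\begin{lemma}\label{lem_pairs}
\begin{enumerate}[(i)]
\item Suppose that $\T\ne1$. Let $v^2=\det\la U_i^*,U_j^*\ra$ for a basis $\{U_i\}$ of the Lie algebra of $\T$, and let $\pr$ be the projection onto the tangent spaces of the $\T$-orbits. For each $\delta>0$, the function $u=\unm\log(\delta+v^2)$ is invariant, and forms an admissible pair with $E=\frac{v^2}{\delta+v^2}\pr$.
\item Suppose that $\T=1\ne\N$, and let $u=\sum_jm_jF_{\ngo_j}\circ h$. Then $e^{-u}$ is a density and $(u,\beta^+)$ is admissible.
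\end{enumerate}
\end{lemma}

\begin{proof}
(i) Automorphisms of a torus have determinant $\pm1$, so $u$ is invariant by \eqref{eq_equiv}. It is smooth, and $E$ is continuous, on all of $M$. The torus acts freely on an open dense set of full measure. There $u$ is a convex function of the orbit metric with gradient $E$, so Lemma \ref{lem_chain}, applied to $\T$, gives the required identity and $\Delta u\ge\tr E\ge|E|^2$. Both extend to $M$ by continuity.

(ii) By \eqref{eq_equiv}, Proposition \ref{prop_git} and Lemma \ref{lem_aut}, we have $u\circ f=u-\log\chi(f)$. Lemma \ref{lem_chain} and $|\beta^+|^2=\tr\beta^+$ give
\begin{equation}\label{eq_u1}
\Delta u-|\beta^+|^2=\textstyle\sum_{i,j}m_j\Hess F_{\ngo_j}(L_{X_i},L_{X_i})+\la\beta^+,\Ric^\N\ra+\la\beta^+,A^*A\ra,
\end{equation}
and each term on the right is non-negative.
\end{proof}

\begin{lemma}\label{lem_L2}
Let $(u,E)$ be admissible, and let $\rho=e^{-F}$ be a density of finite mass with $F$ tame. Then $\Vert E\Vert\le\Vert\Hess F\Vert<\infty$ in $L^2(\rho)$.
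\end{lemma}

\begin{proof}
Integration by parts gives
\[
\Vert\psi_kE\Vert^2\le\I\psi_k^2\rho\,\Delta u=\I\psi_k\rho\,\la E,\psi_k\Hess F-2\Hess\psi_k\ra .
\]
So $\Vert\psi_kE\Vert\le\Vert\Hess F\Vert+2\Vert\Hess\psi_k\Vert$, and Lemma \ref{lem_cut} applies.
\end{proof}

\begin{proposition}\label{prop_key}
Let $\G\backslash M$ be recurrent, let $w$ be as in Lemma \ref{lem_limit}, and let $(u,E)$ be admissible.
\begin{enumerate}[(i)]
\item If $u$ is invariant, then $E=0$.
\item If $e^{-u}$ is a density, then $\Delta u=|E|^2$ and $E=\Hess w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\eps$. Let $a,b$ be the two functions $-\log\phi_0$, $-\log\phi_1$, where $b=-\log\phi_0$ in case (i) and $b=-\log\phi_1$ in case (ii). Let $\kappa_a,\kappa_b$ be the corresponding functions $\nu_i/\xi_i$. They are invariant with cocompact support, and
\[
\Delta a=|\nabla a|^2-\eps+\kappa_a,\qquad\Delta b=|\nabla b|^2-\eps+\kappa_b .
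\]
Both $a$ and $b$ are tame, and $\rho=e^{-a-b}$ is a density of finite mass. Consider the operator $\Delta_b=\Delta-2\la\nabla b,\nabla\cdot\ra$ and the invariant function
\[
\Theta=u-b+\unm|\nabla b|^2 .
\]
Admissibility, the equation for $b$, and \eqref{eq_bochner} give, respectively,
\begin{align*}
\Delta_bu&=\Delta u-2\la E,\Hess b\ra,\\
\Delta_bb&=-|\nabla b|^2-\eps+\kappa_b,\\
\unm\Delta_b|\nabla b|^2&=|\Hess b|^2-|\nabla b|^2+\la\nabla b,\nabla\kappa_b\ra .
\end{align*}
Hence, with $\mathcal E=\Delta u-|E|^2+|\Hess b-E|^2\ge0$,
\begin{equation}\label{eq_Theta}
\Delta_b\Theta=\mathcal E+\eps-\kappa_b+\la\nabla b,\nabla\kappa_b\ra .
\end{equation}

We integrate this against $\rho$. The bounded invariant field $J=\nabla(a-b)$ satisfies
\[
\rho\,\Delta_b\Theta=\divg(\rho\nabla\Theta)+\rho\la J,\nabla\Theta\ra,\qquad\divg(\rho J)=\rho(\kappa_a-\kappa_b).
\]
We have no pointwise bound on $\Theta$ or $\nabla\Theta$. However, for equivariant $F$,
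\[
\la\nabla\Theta,\nabla F\ra=\la E,\Hess F\ra-\la\nabla b,\nabla F\ra+\Hess b(\nabla b,\nabla F),
\]
and $E$, $\Hess a$, $\Hess b$ lie in $L^2(\rho)$ by Lemmas \ref{lem_cut} and \ref{lem_L2}. Taking $F=\psi_k$ and using $\Vert\Hess\psi_k\Vert\to0$, we get
\[
\I\psi_k\divg(\rho\nabla\Theta)=-\I\rho\la\nabla\Theta,\nabla\psi_k\ra\longrightarrow0 .
\]
Taking $F=a$ and $F=b$, we get $\la J,\nabla\Theta\ra\in L^1(\rho)$. Apply Lemma \ref{lem_cut}(ii) to $\Theta_mJ$, where $\Theta_m=\max(-m,\min(\Theta,m))$. As $m\to\infty$, dominated convergence yields
\[
\I\rho\la J,\nabla\Theta\ra=\I\rho\,\Theta\,(\kappa_b-\kappa_a).
\]
Multiplying \eqref{eq_Theta} by $\psi_k\rho$, integrating, and letting $k\to\infty$, we conclude that
\[
\I\rho\,(\mathcal E+\eps)=\I\rho\,\big(\kappa_b-\la\nabla b,\nabla\kappa_b\ra+\Theta(\kappa_b-\kappa_a)\big).
\]
The integrand on the right is supported in a cocompact set independent of $\eps$. Along the sequence of Lemma \ref{lem_limit}, the functions $\rho$, $b$, $\Theta$ converge and $\kappa_a,\kappa_b\to0$ in $C^\infty_{\rm loc}$. So the right-hand side tends to zero, and the limit of $\mathcal E$ vanishes identically. Since $b\to0$ in case (i) and $b\to w$ in case (ii), the proposition follows.
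\end{proof}

\section{The action of the nilradical}\label{sec_nil}

Define $L^*L$ by $\la L^*L\,X,X'\ra=\tr(L_XL_{X'})$. The next theorem extends results of \cite{BL23} and, for part (v), of \cite{MW26}.

\begin{theorem}\label{thm_nil}
Let $\G\backslash M$ be recurrent. Then the nilradical $\N$ of $\G_0$ is simply connected and acts freely. If $\N\ne1$, then the submersion $M\to P=\N\backslash M$ satisfies:
\begin{enumerate}[(i)]
\item $A=0$;
\item $\Hess w=\beta^+=\Id_\ve+\Ric^\N$, $\ |\nabla w|^2=c$, and $\nabla w=-\mcv$;
\item each $L_X$ is a derivation of $\ngo$ preserving the subspaces $\ngo_j$;
\item $h$ is harmonic on the leaves of $\ho$, and $\Ric^P=-\Id+L^*L$;
\item $\Ric^P\le0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem_pairs}(i) and Proposition \ref{prop_key}(i) show that $\T=1$. Assume that $\N\neq1$. Proposition \ref{prop_key}(ii), applied to the pair in Lemma \ref{lem_pairs}(ii), gives $\Hess w=\beta^+$ and the vanishing of each term in \eqref{eq_u1}. Thus $A=0$ and $L_X\ngo_j\subset\ngo_j$.

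Now let $F=F_\ngo-\unm\scal$ and $u=F\circ h$. Then $e^{-u}$ is a density, $F$ is convex, and its gradient is $E=\Id_\ve+\Ric^\N$. Since $A=0$, Lemma \ref{lem_chain} reads $\Delta u=\sum_i\Hess F(L_{X_i},L_{X_i})+|E|^2$. So $(u,E)$ is admissible. Proposition \ref{prop_key} gives $E=\Hess w$ and $\Hess F(L_X,L_X)=0$, whence (iii).

As $e^{-w}$ is harmonic, $|\nabla w|^2=\Delta w=c$. Also $\scal^\N=c-\dim\ngo$ is constant, so $\la\Ric^\N,L_X\ra=0$. For a horizontal field $X$ we have $EX=0$, and therefore
\[
-Xw=X\Delta w+\ric_g(\nabla w,X)=(\divg\Hess w)(X)=-\la E,L_X\ra=-\tr L_X .
\]
This completes (ii). In particular $L_\mcv=-\beta^+$ and $\nabla_X\mcv=0$, so (iv) follows from \eqref{eq_EV} and \eqref{eq_EH}. For later use, note that for $\N$-invariant $F$,
\begin{equation}\label{eq_DeltaP}
\Delta_PF=\Delta F-\la\nabla w,\nabla F\ra=e^{w}\divg(e^{-w}\nabla F).
\end{equation}

For (v), let $\lambda$ be the largest eigenvalue of $L^*L$, a continuous invariant function. Extend a unit $\lambda$-eigenvector $X$ at $p\in P$ by radial parallel transport. Then $\tilde\lambda=|L_X|^2$ is smooth near $p$, with $\tilde\lambda\le\lambda$ and equality at $p$. Since $\sca$ has non-positive curvature, the Weitzenb\"ock formula for the harmonic map $h$ \cite{ES64} gives, at $p$,
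\[
\unm\Delta_P\tilde\lambda\ge\la dh(\Ric^PX),dh(X)\ra=\lambda(\lambda-1).
\]
Let $\zeta=1-r/k$, with $k$ so large that $\zeta^2\lambda$ has a positive maximum on $\{r\le k\}$, and let $p$ be a maximum point. Then $\zeta^2\tilde\lambda$ has a local maximum at $p$, so $\Delta_P\tilde\lambda\le\lambda\,(6|\nabla\zeta|^2\zeta^{-2}-2\zeta^{-1}\Delta_P\zeta)$ there. Hence
\[
\zeta^2\lambda\le1+3|\nabla\zeta|^2+|\Delta_P\zeta|\le1+C/k
\]
at $p$, and so on all of $\{r\le k\}$. Letting $k\to\infty$ gives $\lambda\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_normal}]
By Lemma \ref{lem_aut}, $\N\ne1$. Its action lifts to the universal cover $\tilde M$, with complete, simply connected quotient $\tilde P$. Since $A=0$, a horizontal leaf identifies $\tilde M$ with $\N\times\tilde P$, with metric $h_p+g_{\tilde P}$. The field $\nabla w$ is parallel on $\tilde P$, so $\tilde P=\RR\times Y$ with $t=w/\sqrt c$. Each $L_X$ is symmetric and preserves $\ngo_j$, so the orthogonal complement of $\ngo_j$ does not depend on $p\in\tilde P$. Thus $D=\beta^+=L_{\nabla w}$ is a constant derivation, and $L_{\partial_t}=D/\sqrt c$. This gives the form of the metric. The curves $t\mapsto h_{t,y}$ are geodesics, so the remaining claims follow from Theorem \ref{thm_nil}(ii), (iv) and (v).
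\end{proof}

\section{Unimodular symmetry}\label{sec_unimod}

Assume that $\G$ is unimodular and $\G\backslash M$ is recurrent. By Remark \ref{rem_unimod} and Theorem \ref{thm_nil}(ii), the nilradical of $\Ll:=\G_0$ is trivial, so $\Ll$ is semisimple. We may assume that $\Ll\ne1$. Let $\lgo=\kg\oplus\pg$ be a Cartan decomposition. The connected subgroup $\K$ with Lie algebra $\kg$ contains the centre $\Zz$ of $\Ll$, and $\K/\Zz$ is compact.

Let $\bg=\tg\oplus\ag\oplus\ug$ and $\Q=N_\G(\bg)$ be as in Lemma \ref{lem_borel}. By Lemma \ref{lem_rec}, Theorem \ref{thm_nil} applies to $\Q$. From now on $\N$ and $w$ refer to $\Q$. A compact ideal of $\lgo$ would produce a central torus in $\Q_0$, hence in $\N$, so there is none. Therefore $\ngo\supset\ug$ meets every simple ideal. As $\Ll=\K\Q_0$, it follows that
\begin{equation}\label{eq_span}
\textstyle\sum_{k\in\K}\Ad_k\ngo=\lgo .
\end{equation}
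Recall that $\Hess w\ge0$, with kernel $(\ngo\cdot x)^\perp$ at $x$.

\begin{lemma}\label{lem_tangent}
The field $\nabla w$ is tangent to the $\Ll$-orbits.
\end{lemma}

\begin{proof}
Let $\vartheta$ be a cut-off for the left action of $\Q$ on $\G$, with $\vartheta(e)>0$. It has compact support. The function
\[
\Phi(x)=\int_\G\vartheta(f)\,e^{-w(fx)}\,df
\]
is positive and harmonic. It is the mass of the $\Q$-density $f\mapsto e^{-w(fx)}$ on $\G$, so it does not depend on $\vartheta$ (\S\ref{sec_dens}). Right translations preserve $df$ and take cut-offs to cut-offs. Hence $\Phi$ is $\G$-invariant, and therefore constant. If $X\perp\lgo\cdot x$, then $\Hess(w\circ f)(X,X)=0$ for all $f\in\G$, and so
\[
0=\Hess\Phi(X,X)=\int_\G\vartheta(f)\,e^{-w(fx)}\big(X(w\circ f)\big)^2\,df .
\]
Thus $Xw=0$.
\end{proof}

\begin{lemma}\label{lem_fixed}
The group $\K$ has a fixed point on every $\Ll$-orbit.
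\end{lemma}

\begin{proof}
Give $\lgo$ the inner product defined by the Killing form and the Cartan involution. Let $\{Z_i\}$ be an orthonormal basis of $\kg$, and consider the $\K$-invariant function $\sigma=\sum_i|Z_i^*|^2$. Isotropy groups are compact, so each orbit contains a point $x$ whose isotropy algebra lies in $\kg$. Then $|U^*_x|\ge c_0|U_\pg|$ for all $U\in\lgo$ and some $c_0>0$. For $V\in\pg$, the map $\ad V$ is symmetric and interchanges $\kg$ and $\pg$, so
\[
\sigma(\exp(V)x)\ge c_0^2\textstyle\sum_i|\sinh(\ad V)Z_i|^2\ge c_0^2\sum_i|[V,Z_i]|^2\ge c_1|V|^2,
\]
with $c_1>0$. Since $\Ll=\K\exp\pg$, the restriction of $\sigma$ to $\Ll\cdot x$ has a minimum at some point $y$.

The centre $\Zz$ lies in $\Q$ and acts trivially on $\bg$, so it preserves $w$. Let $\bar w=\int_{\K/\Zz}w\circ k\,dk$. Its Hessian is positive definite on $\lgo\cdot y$ by \eqref{eq_span}, and $\nabla\bar w$ is tangent to the orbits by Lemma \ref{lem_tangent}. As $\bar w$ is $\K$-invariant, at $y$ we have
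\[
\textstyle\sum_i\Hess\bar w(Z_i^*,Z_i^*)=-\sum_i\la\nabla_{Z_i^*}Z_i^*,\nabla\bar w\ra=\unm\la\nabla\sigma,\nabla\bar w\ra=0 .
\]
So all the $Z_i^*$ vanish at $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unimod}]
By Lemma \ref{lem_fixed} and properness, $\K$ is compact. It is then a maximal compact subgroup and its own normaliser. So every orbit is a copy of $\Ll/\K$ containing exactly one point of the fixed set $Y=M^\K$. All orbits are principal, so $\K$ acts trivially on their normal spaces along $Y$, whereas it fixes no non-zero vector in $\pg$. Hence $T_yY=(\lgo\cdot y)^\perp$, and $(f\K,y)\mapsto fy$ is a diffeomorphism $\Ll/\K\times Y\to M$.

The $\K$-modules $\pg_i$ corresponding to the simple ideals are irreducible and pairwise inequivalent. Therefore
\[
g=\textstyle\sum_ie^{2\varphi_i(y)}g_i+g_Y,
\]
where the $g_i$ are the symmetric metrics on the irreducible factors. Choose $V\in\ag\cap\pg_i$ with $\tr\ad V|_\bg\ne0$. Since $e^{-w}$ is a $\Q$-density, $V^*w=-\tr\ad V|_\bg\ne0$. Let $X$ be a vector field on $Y$, extended to the product. Then $Xw=0$ by Lemma \ref{lem_tangent}, so along $Y$
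\[
0=\Hess w(V^*,X)=-\la\nabla w,\nabla_{V^*}X\ra=-(X\varphi_i)\,V^*w .
\]
Thus every $\varphi_i$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cover}]
Manifolds of finite volume are parabolic. Let $\Gamma$ be the deck group and $\G=\Isom(\tilde M)\supset\Gamma$. Then $\G\backslash\tilde M$ is recurrent. Let $e^{-w}$ be a harmonic $\G$-density. The form $dw$ descends to $M$, and $\Delta w=|\nabla w|^2$. For $\psi\in C_c^\infty(M)$ we get $\int_M\psi^2|\nabla w|^2=-2\int_M\psi\la\nabla\psi,\nabla w\ra$, hence
\[
\int_M\psi^2|\nabla w|^2\le4\int_M|\nabla\psi|^2 .
\]
Compact subsets of a parabolic manifold have zero capacity \cite{Gri99}, so $w$ is constant. Thus $\G$ is unimodular, and Theorem \ref{thm_unimod} gives $\tilde M=\Ll/\K\times Y$. As $\Ll=\G_0$ acts trivially on $Y$, the group $\Isom(Y)$ is discrete, and $\Ll\times\Isom(Y)$ has finite index in $\G$.

Suppose that $M$ has finite volume. After passing to a finite cover, $\Gamma\le\Ll\times\Isom(Y)$. Let $\Gamma_1=\Gamma\cap\Ll$. If $O\subset Y$ is a ball disjoint from its translates under $\Isom(Y)$, then $(\Gamma_1\backslash\Ll/\K)\times O$ embeds in $M$. So $\Gamma_1$ is a lattice in $\Ll$. By Borel's density theorem it has finite index in its normaliser \cite[Ch.~V]{Rag72}, which contains the projection of $\Gamma$ to $\Ll$. The elements of $\Gamma$ projecting into $\Gamma_1$ therefore form a subgroup $\Gamma_1\times\Gamma_2$ of finite index, with $\Gamma_2\le\Isom(Y)$.

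For the last claim, Einstein metrics are real analytic \cite[5.26]{Bes87}, so local Killing fields extend to $\tilde M$ \cite{Nom60}.
\end{proof}

\section{Isometric splitting in finite volume}\label{sec_split}

In this section we prove Theorem \ref{thm_finvol}. If (a) holds, then $\G$ preserves the product structure, and $\G_0$ acts only on $S$. Up to an element of $\G_0$, the $S$-component of any $f\in\G$ fixes a given point. The isometries of $S$ which fix this point and normalise $\ggo$ form a compact group, so (b) holds.

Now assume (b), and that $\ggo\ne0$. Let $\bg$ and $\Q$ be as in Lemma \ref{lem_borel}, let $\B=\Q_0$, and let $\N\ne1$ be the nilradical of $\B$. By Lemma \ref{lem_aut}, after replacing $\Q$ by a subgroup of finite index we may assume that it acts trivially on $\bg/\ngo$. By (b) and Lemma \ref{lem_borel},
\begin{equation}\label{eq_bounded}
\Ad(\Q)\subset\Ad(\B)\,C_1\quad\text{with $C_1\subset\Ad(\Q)$ relatively compact in $\Aut(\ggo)$.}
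\end{equation}
We apply \S\S\ref{sec_analysis}--\ref{sec_nil} to $\Q$. By Lemma \ref{lem_limit} we may take $e^{-w}$ of finite mass. Then \eqref{eq_DeltaP} and Lemma \ref{lem_cut}(ii) give:
\begin{equation}\label{eq_liouville}
\begin{gathered}
\text{if $F\in C^\infty(P)$ has bounded, $\Q$-invariant differential}\\
\text{and $\Delta_PF\ge0$, then $\Delta_PF=0$.}
\end{gathered}
\end{equation}

Each $Z\in\bg$ induces a $\Q$-invariant Killing field $\check Z$ on $P$.

\begin{lemma}\label{lem_parallel}
For all $Z\in\bg$, the field $\check Z$ is parallel and $L^*L\,\check Z=\check Z$.
\end{lemma}

\begin{proof}
Let $s=|\check Z|^2$ and $u=\unm\log(1+s)$. We have $\unm\Delta_Ps=|\nabla\check Z|^2-\ric^P(\check Z,\check Z)$. Since $\nabla\check Z$ is skew-symmetric, $|\nabla s|^2\le2s|\nabla\check Z|^2$. Hence
\[
\Delta_Pu\ge\frac{|\nabla\check Z|^2}{(1+s)^2}-\frac{\ric^P(\check Z,\check Z)}{1+s},
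\]
and both terms are non-negative by Theorem \ref{thm_nil}(v). As $\check Z\psi_k=0$, we have $\la\nabla u,\nabla\psi_k\ra=\Hess\psi_k(\check Z,\check Z)/(1+s)$. Thus, by Lemma \ref{lem_cut}(i),
\[
\int_{\Q\backslash M}\psi_k\,e^{-w}\Delta_Pu\le\int_{\Q\backslash M}e^{-w}|\Hess\psi_k|\longrightarrow0 .
\]
So $\nabla\check Z=0$ and $\ric^P(\check Z,\check Z)=0$. Since $\Ric^P\le0$, this means $\Ric^P\check Z=0$.
\end{proof}

\begin{lemma}\label{lem_ell}
There are a Euclidean space $W$ and a smooth map $\ell:P\to W$ such that $|d\ell(X)|=|L_X|$ for all $X$, and $\{d\ell_p(\check Z):Z\in\bg\}=W$ for all $p$.
\end{lemma}

\begin{proof}
By Lie's theorem there is a filtration $0=V_0\subset V_1\subset\dots\subset V_m=\ngo_\CC$ in which $V_j/V_{j-1}\neq 0$ is a full simultaneous eigenspace of $\bg$ in $\ngo_\CC/V_{j-1}$. The weights vanish on $\ngo$, so $\Q$ fixes them and preserves each $V_j$. By \eqref{eq_bounded}, the image of $\Q$ in $\mathsf{PGL}(V_j/V_{j-1})$ is relatively compact. Hence $\Q$ acts conformally for some Hermitian product on $V_j/V_{j-1}$.

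Let $e_\alpha\in V_j$ represent an orthonormal basis, let $\omega_0$ generate the top exterior power of $V_{j-1}$, and put $\omega=(\omega_0\wedge e_\alpha)_\alpha$. By \eqref{eq_equiv}, $F_\omega\circ h$ is $\N$-invariant and changes by additive constants under $\Q$. Its gradient is bounded, because $|L_X|\le|X|$. Since $h$ is harmonic,
\[
\Delta_P(F_\omega\circ h)=\textstyle\sum_i\Hess F_\omega(L_{X_i},L_{X_i})\ge0 .
\]
By \eqref{eq_liouville} this vanishes, so $\omega_0\wedge V_j$ lies in an eigenspace of each $L_X$. By induction on $j$, $L_X$ preserves $V_j$ and acts on $V_j/V_{j-1}$ as a scalar.

Let $d_j=\dim V_j/V_{j-1}$ and $\ell_j=d_j^{-1/2}(F_{V_j}-F_{V_{j-1}})\circ h$, with $F_{V_0}=0$. The scalar just found is $d_j^{-1/2}d\ell_j(X)$. So $\ell=(\ell_1,\dots,\ell_m):P\to\RR^m$ satisfies $|d\ell(X)|=|L_X|$. It is harmonic, as $\Hess F_{V_j}(L_X,L_X)=0$. Moreover, $\ell\circ f=\ell+\tau(f)$ for a homomorphism $\tau:\Q\to\RR^m$. Let $W=\tau(\B)=d\tau(\bg)$. By \eqref{eq_bounded} the subgroup $\tau(\Q)$ is at bounded distance from $W$, hence contained in it.

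Thus each component $F$ of $\ell$ orthogonal to $W$ is $\Q$-invariant and harmonic, with bounded gradient. Applying \eqref{eq_liouville} to $\sqrt{1+F^2}$ shows that $F$ is constant. After a translation, $\ell$ takes values in $W$, and $d\ell(\check Z)=d\tau(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_finvol}]
Let $\dca_p=\bg\cdot p$. By Lemma \ref{lem_parallel}, $\dca^\perp$ is the horizontal lift of a parallel distribution on $P$. For $X\in\dca^\perp$ and $Z\in\bg$,
\[
\la d\ell(X),d\ell(\check Z)\ra=\la X,L^*L\,\check Z\ra=\la X,\check Z\ra=0 .
\]
By Lemma \ref{lem_ell}, $d\ell(X)=0$ and $L_X=0$. Together with $A=0$, this shows that $\dca^\perp$ is parallel on $M$. So $\tilde M=S\times\tilde Y$ with $TS=\dca$, by de Rham's theorem.

There is no Euclidean de Rham factor, so Killing fields of $\tilde M$ are sums of Killing fields of $S$ and $\tilde Y$. The elements of $\ggo$ with zero $\tilde Y$-component form an ideal containing $\bg$, which is $\ggo$ by Lemma \ref{lem_borel}. Thus the $\G_0$-orbits are the leaves of $\dca$, and the universal cover $\tilde\B$ of $\B$ acts transitively on $S$.

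It remains to show that a deck transformation $\gamma=(\gamma_1,\gamma_2)$ has $\gamma_1=\mathrm{id}$. The lifts of $\ell$ and $w$ are functions on $S$, because $Xw=\tr L_X=0$ for $X\in\dca^\perp$, and they are $\gamma_1$-invariant. By Lemmas \ref{lem_parallel} and \ref{lem_ell}, $\ell:\N\backslash S\to W$ is a local isometry of complete connected manifolds, hence an isometry. So for $x\in S$ we have $\gamma_1x=\exp(U)x$ for some $U\in\ngo$.

The flow $\varphi_t$ of $-\nabla w$ commutes with $\gamma_1$ and $\N$. Along it,
\[
\tfrac{d}{dt}|U^*|^2=-2\Hess w(U^*,U^*)\le-2m_1|U^*|^2 .
\]
Therefore $d(\varphi_tx,\gamma_1\varphi_tx)\le|U^*|_{\varphi_tx}\to0$. But $\gamma_1$ commutes with the transitive group $\tilde\B$, so it has constant displacement. Hence $\gamma_1=\mathrm{id}$, and $M=S\times Y$, where $S$ is a simply connected solvmanifold. If $\G$ is connected, then $Y=\G\backslash M$ has finite Riemannian volume, by Remark \ref{rem_unimod} applied to the trivial group acting on $Y$.
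\end{proof}

\section{The spectral threshold}\label{sec_gap}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Let $\G$ be unimodular with $\G_0$ not semisimple, so that $\N\ne1$. Write $\lambda=\lambda_0(\G\backslash M)$. For $\sigma>0$ let $V=1-\eta(\sigma r-1)$, and let $\lambda_\sigma$ be the bottom of the spectrum of $-\Delta+V$ on $L^2(\G\backslash M)$. Then $0\le V\le1$, $|\nabla V|\le C\sigma$, and $\lambda_\sigma\to\lambda$ as $\sigma\to0$.

Since $1-V$ has cocompact support, Rellich's theorem shows that the essential spectrum lies in $[\lambda+1,\infty)$. So for small $\sigma$ there is a positive invariant eigenfunction $e^{-b}$ with eigenvalue $\lambda_\sigma$, such that $\rho=e^{-2b}$ has mass one. It satisfies $\Delta b=|\nabla b|^2+\lambda_\sigma-V$, and $b$ is tame as in Lemma \ref{lem_res}. In $L^2(\rho)$ we have $\Vert\nabla b\Vert^2\le\lambda_\sigma$. By \eqref{eq_bochner},
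\[
\unm\divg(\rho\nabla|\nabla b|^2)=\rho\,\big(|\Hess b|^2-|\nabla b|^2-\la\nabla b,\nabla V\ra\big),
\]
and the left-hand side has mass zero by Lemma \ref{lem_cut}. Lemma \ref{lem_L2} now gives, for each admissible pair,
\[
\Vert E\Vert^2\le4\Vert\Hess b\Vert^2\le4\big(\lambda_\sigma+C\sigma\sqrt{\lambda_\sigma}\big).
\]
We use the pairs in Lemma \ref{lem_pairs}. If $\T=1$, then $\Vert E\Vert^2=c\ge1$. Otherwise $\Vert E\Vert^2\to\dim\T\ge1$ as $\delta\to0$. Letting $\sigma\to0$, we obtain $4\lambda\ge1$.
\end{proof}

\section{An example}\label{sec_example}

The following is an instance of the constructions in \cite{Lot07,LT25}. What matters for us is that a suitable covering of the base is recurrent.

\begin{proposition}\label{prop_example}
There is a complete, irreducible, inhomogeneous manifold $(M^6,g)$ with $\ric_g=-g$, and closed groups of isometries $\G_1\le\G_2$ with $\G_1=(\G_2)_0\ne1$, such that $\G_1\backslash M$ is recurrent and $\G_2\backslash M$ is compact.
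\end{proposition}

\begin{proof}
Let $\pi:\Sigma\to\CC/\Lambda$ be a double cover of an elliptic curve, branched at two points. Then $\Sigma$ has genus two. Let $g_0$ be its hyperbolic metric, and write $\pi^*|dz|^2=\kappa g_0$ with $\kappa\ge0$. The equation $\Delta_{g_0}\varphi=e^{2\varphi}-1-\kappa$ has the subsolution $0$ and large constant supersolutions, hence a smooth solution. The metric $g_\Sigma=e^{2\varphi}g_0$ satisfies $\ric_\Sigma=-g_\Sigma+\pi^*|dz|^2$.

Let $Y\to\Sigma$ be the induced covering with deck group $\Lambda$. Then $\pi$ lifts to a branched double cover $y:Y\to\CC$. Identifying $\CC$ isometrically with the plane $y_1+y_2+y_3=0$ in $\RR^3$, we obtain three harmonic functions $y_j$ on $Y$. On $M=\RR^3\times\RR\times Y$ put
\[
g=\textstyle\sum_je^{2\ell_j}dx_j^2+dt^2+g_Y,\qquad\ell_j=t/\sqrt3+y_j .
\]
Let $P=\RR\times Y$ and $e_j=e^{-\ell_j}\partial_{x_j}$. For this multiply warped product the mixed Ricci curvatures vanish, and
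\begin{align*}
\ric_g(e_j,e_j)&=-\Delta_P\ell_j-\la\nabla\ell_j,\textstyle\sum_i\nabla\ell_i\ra=-1,\\
\ric_g|_{TP}&=\ric^P-\textstyle\sum_j(\Hess\ell_j+d\ell_j^2)=-g_P .
\end{align*}
Translations in $x$, and translations in $t$ combined with rescalings of $x$, generate a connected group $\G_1=\RR\ltimes\RR^3$ of isometries with orbit space $Y$. On invariant functions $\Delta=\Delta_Y$. As $Y$ has quadratic volume growth, $\G_1\backslash M$ is recurrent. Each $\lambda\in\Lambda\subset\RR^3$ acts isometrically, by the deck transformation of $Y$ together with $x_j\mapsto e^{-\lambda_j}x_j$. This gives $\G_2=(\RR\times\Lambda)\ltimes\RR^3$, with orbit space $\Sigma$. In particular, $M$ is complete.

Up to a sign convention, the curvature operator acts by
\[
e_i\wedge e_j\mapsto\la\nabla\ell_i,\nabla\ell_j\ra\,e_i\wedge e_j,\qquad e_j\wedge X\mapsto e_j\wedge(\Hess\ell_j+d\ell_j^2)X\quad(X\in TP).
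\]
At a ramification point, $dy=0$ and each $\Hess y_j$ is non-degenerate on $TY$. So there the image of the curvature operator contains $e_1\wedge TM$, which generates $\mathfrak{so}(6)$. Thus $M$ is irreducible. It is not simply connected, hence not homogeneous by Theorem \ref{thm_finvol}.
\end{proof}

\appendix

\section{Two facts from Lie theory}\label{app_lie}

Let $\ggo$ be the Lie algebra of $\G$, with radical $\rg$ and nilradical $\ngo$.

\begin{lemma}\label{lem_aut}
The group $\Aut(\ggo)$ acts on $\rg/\ngo$ through a finite group, and $|\det\varphi|=\big|\det\varphi|_\ngo\big|$ for all $\varphi\in\Aut(\ggo)$.
\end{lemma}

\begin{proof}
Derivations map $\rg$ into $\ngo$, and the real algebraic group $\Aut(\ggo)$ has finitely many components. This gives the first claim. The second follows, since automorphisms of $\ggo/\rg$ preserve its non-degenerate Killing form.
\end{proof}

Choose a Levi factor with Iwasawa decomposition $\lgo=\kg\oplus\ag\oplus\ug$, and a maximal abelian subalgebra $\tg$ of the centraliser of $\ag$ in $\kg$. We call the solvable subalgebra $\bg=\rg\oplus\tg\oplus\ag\oplus\ug$ a \emph{Borel subalgebra}.

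\begin{lemma}\label{lem_borel}
No proper ideal of $\ggo$ contains $\bg$. The normaliser $\Q=N_\G(\bg)$ is closed and cocompact in $\G$, with Lie algebra $\bg$. Moreover, $\Ad(\G_0)=\Ad(\Q_0)\,C_0$ for a compact set $C_0\subset\Aut(\ggo)$.
\end{lemma}

\begin{proof}
We use the structure theory in \cite[Ch.~VI]{Kna02}. The algebra $\bg/\rg$ contains the Cartan subalgebra $\tg\oplus\ag$ of $\lgo$. So it meets every simple ideal and is its own normaliser. Let $\K$ be the connected subgroup with Lie algebra $\kg$. The Levi and Iwasawa decompositions give $\G_0=\Q_0\K$. The group $C_0=\Ad_\ggo(\K)$ is compact, because a connected linear semisimple group has finite centre. Any two Borel subalgebras are conjugate under $\G_0$, so $\G=\Q\G_0=\Q\K$. Since $\ker\Ad\subset\Q$, the quotient $\Q\backslash\G$ is a continuous image of $C_0$, hence compact.
\end{proof}

\end{document}
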